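# Cutwidth of graphs and hypergraphs: a $2^{O(k\log k)}n^{O(1)}$-time algorithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known algorithms deciding whether a graph has cutwidth at most $k$ run in time with an exponent at least quadratic in $k$. We give a deterministic algorithm running in time $2^{O(k\log k)}n^{O(1)}$, which also produces a layout. Under the Exponential Time Hypothesis, this exponent is optimal up to the factor $\log k$. The algorithm works for hypergraphs with edges of bounded size, and so it gives the same bound for the path-width of graphs of bounded degree.

The proof uses partial layouts called limbs, which resemble the limbs of Adler, Kanté, and Kwon for distance-hereditary graphs. Every optimal layout can be assembled from limbs, each of which sees the rest of the graph as a single marker. There may be $n^{\Omega(k)}$ limbs, and we show that it suffices to keep $2^{O(k\log k)}n$ of them.

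## 1. Introduction

The *cutwidth* of a graph is the least $k$ such that its vertices can be ordered with at most $k$ edges leaving each prefix. Computing it is NP-hard even on planar subcubic graphs [12], and takes polynomial time on trees [17]. Thilikos, Serna, and Bodlaender [16] decide whether the cutwidth is at most $k$ in time $2^{O(k^2)}n$. Giannopoulou et al. [6] give a simpler algorithm running in time $2^{O(k^2\log k)}n$. For recent work on other parameterizations, see [8].

The algorithm of [16] uses the typical sequences of Bodlaender and Kloks [3], as does the $2^{O(k^2)}n$-time algorithm for path-width [3, 5]. In this method, the boundary of a subgraph divides a layout into $\Theta(k)$ intervals, and $\Theta(k)$ bits are stored for each interval. Bodlaender, Jaffke, and Telle [2] pose the challenge of improving the resulting bounds for path-width and tree-width. Korhonen and Lokshtanov [9] did so for tree-width. For cutwidth and path-width, we know of no earlier algorithm running in time $2^{o(k^2)}n^{O(1)}$, even on subcubic graphs. We obtain one for cutwidth.

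**Theorem 6.1.** *Given an integer $k\ge1$ and a hypergraph with edges of size at most $\Delta$, one can find a layout of width at most $k$, or decide that none exists, in time $(\Delta k)^{O(\Delta k)}n^{O(1)}$. For graphs, the running time is $2^{O(k\log k)}n^{O(1)}$.*

For path-width we get the same improvement when the degree is bounded. The case of unbounded degree remains open.

**Corollary 7.1.** *For every fixed $\Delta$, one can decide in time $2^{O(k\log k)}n^{O(1)}$ whether a graph of maximum degree at most $\Delta$ has path-width at most $k$, and if so find a path-decomposition of width at most $k$.*

Theorem 8.1 shows that cutwidth has no $2^{o(k)}n^{O(1)}$-time algorithm under the Exponential Time Hypothesis (ETH).

Our method has a parallel in the algorithm of Adler, Kanté, and Kwon [1] for the linear rank-width of distance-hereditary graphs. It treats a branch of the split decomposition as a smaller instance, a *limb*, in which one marked vertex accounts for everything outside. A short list of widths then describes the limb. Such lists go back to the algorithms for trees in [4, 17].

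We borrow the name, and take our limbs from an unknown optimal layout. At a fixed position in this layout, a union of components of the two sides can be described using a single marker. It therefore needs only two typical sequences.

The difficulty is that the boundary edges of a limb can slide independently along long parts of the graph, which creates too many limbs. We prove that a limb can be pushed along a chain of minimum cuts at no cost, except at $O(k^6)$ critical places. The orderings needed for pushing are learned from limbs that have already been found.

We also use two known techniques. Our uncrossing arguments are in the style of the commitment lemmas of Tamaki [15] and Nagamochi [13] and the linked orderings of [6]. Our branching on minimum cuts follows ideas of Marx [10] and of Marx, O'Sullivan, and Razgon [11].

Section 2 fixes notation. Section 3 defines limbs, and Section 4 builds an optimal layout from them. Section 5 studies limbs along chains of minimum cuts, and Section 6 gives the algorithm. Sections 7 and 8 treat path-width and the lower bound.

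## 2. Preliminaries

### 2.1. Hypergraphs and cuts

Let $H=(V,E)$ be a hypergraph, possibly with parallel edges, and let $n=|V|+|E|$. Every edge has at least $2$ and at most $\Delta$ vertices, where $\Delta\ge2$. Two vertices are *adjacent* if they lie in a common edge. Connectedness and components of a vertex set refer to this adjacency. A set $X$ *splits* a set $B$ if both $B\cap X$ and $B\setminus X$ are nonempty.

Let $\partial X$ be the set of edges split by $X$, and let $f(X)=|\partial X|$. A *layout* is an ordering of $V$, and its *width* is the maximum of $f$ over its prefixes. The cutwidth of $H$ is the minimum width of a layout.

We have $f(X)=f(V\setminus X)$, and

$$f(A\cap B)+f(A\cup B)\le f(A)+f(B),\qquad f(A\setminus B)+f(B\setminus A)\le f(A)+f(B).\tag{1}$$

For disjoint $A$ and $B$, the equality $f(A\cup B)=f(A)+f(B)$ holds exactly when no edge meets both sets.

Write $[A,B]=\{W: A\subseteq W\subseteq B\}$. A *minimizer* of $[A,B]$ is a member on which $f$ is smallest. By (1), the minimizers are closed under union and intersection. The least one, the greatest one, and a maximal chain of them can be computed in polynomial time by maximum flows.

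We write $A\sqsubseteq B$ if $A\subseteq B$ and $B$ is a minimizer of $[A,B]$.

**Lemma 2.1.** *If $A\sqsubseteq B$ and $A\subseteq Z$, then $Z\sqs\!\!\!\!{}$*$\;\sqsubseteq Z\cup B$. *The relation $\sqsubseteq$ is transitive. If $A\sqsubseteq B$ and $A'\sqsubseteq B'$, then $A\cup A'\sqsubseteq B\cup B'$.*

*Proof.* For $W\supseteq A$ we have $f(W\cap B)\ge f(B)$, so $f(W\cup B)\le f(W)$ by (1). This proves the first statement. If $B\sqsubseteq C$ and $W\in[A,C]$, then $f(C)\le f(W\cup B)\le f(W)$, which proves transitivity. The last statement follows from the first two. ∎

### 2.2. Sequences

For nonempty integer sequences $a$ and $b$, write $a\preceq b$ if repeating entries turns them into sequences $a^*$ and $b^*$ of equal length with $a^*\le b^*$ entrywise. We call such a pair $(a^*,b^*)$ an *alignment*. The relation $\preceq$ is transitive and is preserved by concatenation. It can be tested by searching for a monotone path in a grid.

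A sequence over $\{0,\dots,k\}$ is *short* if it has at most $2k+1$ entries. There are $2^{O(k\log k)}$ short sequences.

**Lemma 2.2** (Bodlaender and Kloks [3, Section 3]). *For every sequence $a$ over $\{0,\dots,k\}$, there is a short sequence $b$ with $a\preceq b\preceq a$.*

A *merge* of $(a_0,\dots,a_p)$ and $(b_0,\dots,b_q)$ is the sequence of sums $a_i+b_j$ along a path from $(0,0)$ to $(p,q)$ that increases one coordinate by one at each step.

**Lemma 2.3.** *If $a'\preceq a$, $b'\preceq b$, and $c$ is a merge of $a$ and $b$, then some merge $c'$ of $a'$ and $b'$ satisfies $c'\preceq c$.*

*Proof.* By symmetry and transitivity we may assume that $b'=b$. Follow the path defining $c$. Whenever it reaches a new index $i$ of $a$, run through the entries of $a'$ aligned with $a_i$, keeping the index of $b$ fixed. Stay at the last of these entries until $i$ changes. ∎

## 3. Limbs

In Sections 3–5, we fix $k\ge1$ and a connected hypergraph $H$ with a distinguished vertex $\rho$, the *root*. We assume that each vertex lies in at most $2k$ edges, as it must if the cutwidth is at most $k$.

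A *side* is a sequence of distinct vertices other than $\rho$ whose prefixes $\emptyset=X_0,X_1,\dots,X_p=X$ satisfy $f(X_t)\le k$. Its *profile* is $(f(X_0),\dots,f(X_p))$.

A *limb* $\Lambda$ consists of a left side $x_1,\dots,x_p$ and a right side $y_1,\dots,y_q$ with disjoint vertex sets $X$ and $Y$. We put $V(\Lambda)=X\cup Y$. One should picture the layout
$$x_1,\dots,x_p,\ \ast,\ y_q,\dots,y_1,$$
where the marker $\ast$ stands for all other vertices. The profile of a limb is the pair of profiles of its sides, and pairs are compared coordinatewise.

A limb $\Lambda'$ *dominates* $\Lambda$ if $V(\Lambda)\sqsubseteq V(\Lambda')$ and the profile of $\Lambda'$ is $\preceq$ the profile of $\Lambda$. Domination is transitive and can be tested in polynomial time.

We build limbs with two operations.

**Shifts.** Choose $u\ne\rho$ and $0\le j\le q$. Take the left side $x_1,\dots,x_p,u,y_q,\dots,y_{j+1}$, omitting $u$ if $u\in V(\Lambda)$, and take the right side $y_1,\dots,y_j$. If the result is a limb, it is a *shift* of $\Lambda$. We also allow this operation with left and right exchanged.

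**Joins.** Let $\Lambda_1$ and $\Lambda_2$ have vertex sets $N_1$ and $N_2$, and let $Z$ be the least minimizer of $[N_1\setminus N_2,N_1]$. Restrict $\Lambda_1$ to $Z$ and $\Lambda_2$ to $N_2\setminus Z$. A *join* is a limb obtained by interleaving the two resulting left sides and interleaving the two resulting right sides. Its vertex set is $N_1\cup N_2$.

**Lemma 3.1.** *Each restricted side in a join has a profile $\preceq$ its original profile.*

*Proof.* If $A\subseteq N_1$, then $f(A\cup Z)\ge f(Z)$, so $f(A\cap Z)\le f(A)$. If $A\subseteq N_2$, then $f(Z\setminus A)\ge f(Z)$, so $f(A\setminus Z)\le f(A)$. Both steps use (1). ∎

A prefix $Q$ of a side $X$ is a *valley* if $f(W)>f(Q)$ whenever $Q\subsetneq W\subseteq X$. Both $\emptyset$ and $X$ are valleys. The values of successive valleys increase strictly, so there are at most $k+1$ of them.

Let $X_t^+$ be the first valley containing $X_t$. The side is *normal* if $X_t^+$ is a minimizer of $[X_t,X]$ for every $t$. The *slack* of a valley $Q$ is
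$$\max\{f(X_t)-f(Q): X_t^+=Q\}.$$

**Lemma 3.2.** *In polynomial time, every side can be reordered into a normal side whose profile is $\preceq$ the original profile.*

*Proof.* Suppose that $X_s\neq X$ is a valley and that the required property holds for $t\le s$. This is true for $s=0$. Let $Q$ be the greatest minimizer of $[X_{s+1},X]$. Move $Q$ in front of $X\setminus Q$, preserving the order within each set. Then $Q$ is the next valley, and the required property holds up to $Q$.

From position $s+1$ on, the new prefixes are the sets $X_t\cap Q$ followed by the sets $X_t\cup Q$, for $t>s$. By (1), both have value at most $f(X_t)$.

Let $u>s$ maximize $f(X_u)$. Align $X_t\cap Q$ with $X_t$ for $t\le u$, and align $X_t\cup Q$ with $X_t$ for $t\ge u$. Align all remaining sets with $X_u$. This shows that the new profile is $\preceq$ the old one. Now repeat from $Q$. ∎

## 4. Decomposing an optimal layout into limbs

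In this section, suppose that $H$ has a layout $\sigma$ of width at most $k$ ending in $\rho$, and that $V\setminus\{\rho\}$ is connected. For a vertex $z$, let $P(z)$ and $F(z)$ be the sets of vertices before and after $z$.

A *seed* is a nonempty set of at most $2k$ vertices, all equal or adjacent to some one vertex. There are at most $n(2k\Delta+1)^{2k}$ seeds.

A *piece at $z$* is a set $L$ with the following properties.

1. $L$ is a union of components of $P(z)$ and components of $F(z)$.
2. $V\setminus L$ is connected and contains $\rho$.
3. $L$ is empty, or some seed contained in $L$ meets every component of $L$.

Let $\Lambda(L,z)$ have left side $L\cap P(z)$ in the order $\sigma$, and right side $L\cap F(z)$ in the reverse order.

For every prefix $A\subseteq P(z)$ of $\sigma$, property 1 gives $\partial(L\cap A)\subseteq\partial A$. The same holds for suffixes contained in $F(z)$. Hence $\Lambda(L,z)$ is a limb, and property 1 alone implies $f(L)\le2k$.

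**Proposition 4.1.** *Let $\mathcal L$ be a set of limbs containing the empty limb. Suppose that, for every nonempty piece $L$ at a vertex $z$, if a shift or join of members of $\mathcal L$ dominates $\Lambda(L,z)$, then some member of $\mathcal L$ does too. Then some member of $\mathcal L$ has left side $V\setminus\{\rho\}$.*

*Proof.* We prove by induction on $|L|$ that every $\Lambda(L,z)$ is dominated by a member of $\mathcal L$. The case $L=\emptyset$ is immediate.

*Case 1. $L$ is the disjoint union of two nonempty pieces $L_1,L_2$ at $z$.*

No edge meets both $L_1\cap P(z)$ and $L_2\cap P(z)$, and the same holds for $F(z)$. Thus each side of $\Lambda(L,z)$ has as its profile a merge of the corresponding profiles of $\Lambda(L_1,z)$ and $\Lambda(L_2,z)$.

By induction, members of $\mathcal L$ dominate these two limbs. By Lemmas 2.3 and 3.1 and the inequality $f(A\cup B)\le f(A)+f(B)$, some join of these members has a profile $\preceq$ that of $\Lambda(L,z)$. By Lemma 2.1, this join dominates $\Lambda(L,z)$.

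*Case 2. There is no such partition.*

Then $L$ is connected. Otherwise we could split off one of its components, because each component is adjacent to $V\setminus L$.

Choose a component $K\subseteq L$ of $P(z)$ or $F(z)$ that is adjacent to $V\setminus L$. By symmetry, assume that $K\subseteq P(z)$. If a component $L'$ of $L\setminus K$ were adjacent to $V\setminus L$, then $L'$ and $L\setminus L'$ would be connected and have connected complements. They would be pieces at $z$, giving Case 1. So every vertex of $L$ adjacent to $V\setminus L$ belongs to $K$. Let $u$ be the last such vertex in $\sigma$.

We claim that $L-u$ is a piece at $u$. For $e\in\partial L$, all vertices of $e\cap L$ lie in $K$ and are no later than $u$. No vertex of $e\setminus L$ lies in $P(z)$, so all of them are later than $u$. Every other edge lies inside or outside $L$. This proves property 1. Property 2 holds by the choice of $u$. Finally, $L-u$ has at most $f(L-u)\le2k$ components, each adjacent to $u$, which gives property 3.

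Let $a$ and $b=(b_0,\dots,b_q)$ be the profiles of the sides of $\Lambda(L-u,u)$. Let $Y_i$ be the prefixes of its right side. No edge meets both $Y_i$ and $V\setminus L$, so $f(L\setminus Y_i)=f(L)+b_i$. Therefore, for some $j$, the profiles of $\Lambda(L,z)$ are
$$\bigl(a,\ f(L)+b_q,\dots,f(L)+b_j\bigr)\quad\text{and}\quad(b_0,\dots,b_j).$$

Let $\Lambda'\in\mathcal L$ dominate $\Lambda(L-u,u)$, and put $N=V(\Lambda')\cup\{u\}$. Lemma 2.1 gives $L\sqsubseteq N$. Every prefix $Y'$ of the right side of $\Lambda'$ satisfies
$$f(N\setminus Y')\le f(N)+f(Y')\le f(L)+f(Y').$$
Shift $\Lambda'$ using $u$ and an index of its right profile that is aligned with $j$. The resulting limb dominates $\Lambda(L,z)$. This completes the induction.

Finally, $V\setminus\{\rho\}$ is a piece at $\rho$, with right profile $(0)$. Since $H$ is connected, a limb dominating its limb has an empty right side. ∎

## 5. Limbs along chains of minimum cuts

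Let $S$ and $T$ be disjoint nonempty sets with $\rho\in T$. Let $\lambda=\lambda(S,T)$ be the minimum of $f$ on $[S,V\setminus T]$, and assume that $\lambda\le2k$. Fix a maximal chain of minimizers
$$C_0\subsetneq C_1\subsetneq\dots\subsetneq C_m.$$
Its *atoms* are the sets $B_i=C_i\setminus C_{i-1}$.

For $P\subseteq B_i$, put $g_i(P)=f(C_{i-1}\cup P)-\lambda$. This is zero for $P\in\{\emptyset,B_i\}$ and positive otherwise. The *cost* of an ordering of $B_i$ is the maximum of $g_i$ over its prefixes.

The *type* of the atom is the triple $(B_i,I,O)$. Here $I$ consists of the edges meeting both $B_i$ and $C_{i-1}$, and $O$ consists of the edges meeting both $B_i$ and $V\setminus C_i$. The type determines $g_i$.

By Menger's theorem, there are $\lambda$ edge-disjoint paths from $C_0$ to $V\setminus C_m$, where a path alternates between vertices and incident edges. Fix such paths. Each has exactly one edge in $\partial C_i$. Its vertices before that edge lie in $C_i$, and those after it lie outside $C_i$.

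### 5.1. Counting atoms

**Lemma 5.1.** *A set $X$ with $f(X)\le k$ splits at most $3k$ atoms.*

*Proof.* Put $A_i=(X\cup C_0)\cap C_i$. Applying (1) to $A_i$ and $C_{i-1}$ gives $f(A_i)\ge f(A_{i-1})+g_i(X\cap B_i)$. Also $f(A_0)=\lambda$ and $f(A_m)\le f(X)+2\lambda$. Hence $\sum_i g_i(X\cap B_i)\le3k$. ∎

The next lemma will bound the amount that our algorithm has to learn.

**Lemma 5.2.** *If $H$ has cutwidth at most $k$, then there is a family $\mathcal A$ of $2^{O(k)}n^3$ types with the following property. In every chain as above, all but at most $12k^2$ atoms have their type in $\mathcal A$.*

*Proof.* Fix a layout of width at most $k$. Given a chain, call the ends of its $\lambda$ paths *terminals*. There are at most $4k$ terminals, and none belongs to an atom. By Lemma 5.1, at most $12k^2$ atoms are split by a prefix ending at a terminal.

Every other atom $B_i$ lies in an interval $Z$ of the layout that contains no terminal. Consider the function
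$$\varphi(P)=f((C_i\setminus Z)\cup P),\qquad P\subseteq Z.$$
The paths show that $\varphi\ge\lambda$. Thus $C_{i-1}\cap Z$ and $C_i\cap Z$ minimize $\varphi$, and no set strictly between them does. The minimizers of $\varphi$ are closed under union and intersection, so none of them splits $B_i$. It follows that $B_i$ is a class of the equivalence relation "belonging to the same minimizers of $\varphi$".

Up to an additive constant, $\varphi$ is determined by $Z$ and two bits for each edge of $\partial Z$. These bits say whether the edge meets $C_i\setminus Z$ and whether it meets $V\setminus(C_i\cup Z)$. Since $f(Z)\le2k$, there are at most $n^2\cdot4^{2k}\cdot n$ possibilities for $B_i$, over all chains. Since $f(B_i)\le4k$, each gives $2^{O(k)}$ types. ∎

### 5.2. Spanning sets

Fix an index $a$. For $Z\subseteq C_m\setminus C_a$, let $r(Z)$ be the minimum of $f$ on $[Z,C_m\setminus C_a]$. The function $r$ is monotone and takes values in $\{0,\dots,4k\}$. We say that $Z$ *spans* $B_j$ if $r(Z\cup B_j)=r(Z)$. The empty set spans no atom.

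A set $\Gamma$ is *separated* in a limb with sides $X,Y$ if $\Gamma\subseteq X\cup Y$ and no edge meets both $X\cap\Gamma$ and $Y\cap\Gamma$.

**Lemma 5.3.** *Let $a<j\le h\le m$, let $D\in\{C_{j-1},V\setminus C_j\}$, and put $g(P)=f(D\cup P)-\lambda$ for $P\subseteq B_j$. Suppose that $Z\subseteq D\cap(C_h\setminus C_a)$ spans $B_j$. Then there is $W\in[Z,D\cap(C_h\setminus C_a)]$ such that $f(W)=f(W\cup B_j)=r(Z)$ and the following hold.*

*(i) $f(A\cup W)\le f(A)$ for all $A\supseteq Z$.*

*(ii) $f(A\cup P)\le f(A)+g(P)-g(A\cap P)$ for all $A\supseteq W$ and $P\subseteq B_j$.*

*(iii) If $W$ is contained in a set separated in a limb, and $Z$ lies in one side of that limb, then $W$ lies in the same side.*

*Proof.* Let $W'\subseteq C_m\setminus C_a$ and $a\le s\le m$. Both $W'\cup C_s$ and $C_s\setminus W'$ have value at least $\lambda$. By (1), neither intersecting $W'$ with $C_s$ nor removing $C_s$ from $W'$ increases its value.

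We can therefore choose a minimizer $W'$ of $[Z\cup B_j,C_m\setminus C_a]$ contained in $C_h\cap(D\cup B_j)$. For the same reason, $W=W'\cap D$ has $f(W)\le f(W')=r(Z)$. Equality holds because $Z\subseteq W$. In particular $Z\sqsubseteq W$, and (i) follows from Lemma 2.1.

Apply (1) to $W\cup P$ and $D$, and then to $W\cup B_j$ and $D\cup P$. This gives
$$f(W)+g(P)\le f(W\cup P)\le f(W\cup B_j)+g(P).$$
So $f(W\cup P)=f(W)+g(P)$ for every $P\subseteq B_j$. Applying (1) to $A$ and $W\cup P$ now gives (ii).

For (iii), suppose that $Z\subseteq X$. Then $r(Z)=f(W)=f(W\cap X)+f(W\cap Y)$ and $f(W\cap X)\ge r(Z)$. Thus $f(W\cap Y)=0$, and $W\cap Y$ is empty because $H$ is connected. ∎

An atom contained in a side *inherits* two orderings from it: the order on that side and its reverse. Such an atom is *light* if no valley splits it and one of these orderings has cost at most the slack of the first valley containing it.

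**Lemma 5.4.** *Let $\Gamma=C_h\setminus C_a$ be separated in a limb with a normal side $X$. Among the atoms in $\Gamma$ that meet $X$, all but at most $3k(k+1)+3k(4k+1)^2$ are contained in $X$ and are light.*

*Proof.* By Lemma 5.1, at most $3k(k+1)$ atoms are split by a valley. These include the atoms split by $X$. Suppose that more than $3k(4k+1)^2$ of the remaining atoms are not light.

None of them is a singleton, since a singleton has cost zero. The *lifetime* of an atom is the interval of indices $t$ for which $X_t$ splits it. Each index lies in at most $3k$ lifetimes. Since interval graphs are perfect, more than $(4k+1)^2$ of our atoms have pairwise disjoint lifetimes.

List these atoms in the order of their lifetimes. By the Erdős–Szekeres theorem, $4k+2$ of them have monotone indices in the chain. Since $r\le4k$, one of these, say $B_j$, is spanned by the union $Z$ of those preceding it. Apply Lemma 5.3 with $D=C_{j-1}$ if the indices increase, and with $D=V\setminus C_j$ if they decrease. By (iii), the resulting set $W$ lies in $X$.

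Let $t$ belong to the lifetime of $B_j$. Then $Z\subseteq X_t$, and $X_t^+$ is the first valley $Q$ containing $B_j$. Normality, (ii), and (i) give
$$f(Q)\le f(X_t\cup W\cup B_j)\le f(X_t)-g(X_t\cap B_j).$$
So $g(X_t\cap B_j)$ is at most the slack of $Q$.

For the first choice of $D$ we have $g(P)=g_j(P)$. For the second we have $g(P)=g_j(B_j\setminus P)$. Thus one of the two inherited orderings shows that $B_j$ is light, a contradiction. ∎

### 5.3. Critical atoms

A *table* assigns an ordering to every type of atom. Fix a table. Let $c_i$ be the cost of its ordering of $B_i$, replaced by $k+1$ if it is larger than $k$. A limb *improves* an atom contained in one of its sides if an inherited ordering is cheaper than the ordering in the table.

Every atom $B_i$ meets an edge of $\partial C_{i-1}$, since otherwise $f(C_i)=\lambda+f(B_i)>\lambda$. Choose one such edge, and let $p_i$ be the path containing it. Put
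$$\ell=3k(k+1)+3k(4k+1)^2+12k^2.$$

An index $i>a$ is *$a$-ordinary* if there are $\ell+1$ pairwise disjoint sets $J\subseteq\{a+1,\dots,i-1\}$, each satisfying these conditions:

- $(p_j,c_j)=(p_i,c_i)$ for all $j\in J$;
- $\bigcup_{j\in J}B_j$ spans $B_i$.

Otherwise $i$ is *$a$-critical*. These notions depend on the chain and the table, but not on any limb.

**Lemma 5.5.** *There are $O(k^6)$ $a$-critical indices.*

*Proof.* There are at most $2k(k+2)$ pairs $(p_i,c_i)$. For each pair, start with $\ell+1$ empty sets and process the indices with that pair in increasing order. Add $i$ to one of the sets whose atoms do not span $B_i$, if there is one. If there is none, then $i$ is ordinary. Each addition increases the value of $r$ for its set, so each set receives at most $4k$ indices. ∎

An *insertion* of $B_i$ into a limb chooses a prefix $Q$ of one side. It places the vertices of $B_i\setminus Q$ immediately after $Q$, in the order given by the table, and deletes their other occurrences from both sides.

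**Proposition 5.6.** *Let $\Lambda$ have normal sides and improve at most $12k^2$ atoms. Suppose that $\Gamma=C_{i-1}\setminus C_a$ is separated in $\Lambda$ and that $i$ is $a$-ordinary. Then some insertion of $B_i$ yields a limb that dominates $\Lambda$ and in which $C_i\setminus C_a$ is separated.*

*Proof.* Consider the edges of $p_i$ from its edge in $\partial C_a$ to its edge in $\partial C_{i-1}$. Consecutive ones share a vertex of $\Gamma$. As $\Gamma$ is separated, all vertices of $\Gamma$ on these edges lie in the same side, say $X$. Hence every atom $B_j\subseteq\Gamma$ with $p_j=p_i$ meets $X$.

By Lemma 5.4 and the choice of $\ell$, one of the $\ell+1$ sets $J$ has all its atoms contained in $X$, light, and not improved. Let $Z$ be their union, and let $Q$ be the first valley containing $Z$. Then $Q$ is the first valley containing some $B_j$ with $j\in J$. So $c_i=c_j$ is at most the slack of $Q$, which is at most $k$.

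Apply Lemma 5.3 to $Z$ and $B_i$ with $D=C_{i-1}$. We obtain $W\subseteq\Gamma$, and $W\subseteq X$ by (iii). By (i), $f(Q\cup W)\le f(Q)$. Since $Q$ is a valley, $W\subseteq Q$. By (ii),
$$f(A\cup B_i)\le f(A)\qquad\text{for all }A\supseteq W.\tag{2}$$

Insert $B_i$ after $Q$. Inequality (2) gives $V(\Lambda)\sqsubseteq V(\Lambda)\cup B_i$. Applied to complements, it also gives $f(Y_t\setminus B_i)\le f(Y_t)$ for every prefix $Y_t$ of the other side.

On the side $X$, the inserted prefixes have value at most $f(Q)+c_i$ by (ii). Each prefix $X_t\supseteq Q$ is replaced by $X_t\cup B_i$, whose value is no larger by (2).

Let $X_u$ attain the slack of $Q$. The old values from $X_u$ to $Q$ lie between $f(Q)$ and $f(X_u)$. Align all new prefixes from $X_u$ to $Q\cup B_i$ with the old prefix $X_u$. Then align $Q\cup B_i$ with all old prefixes from $X_u$ to $Q$. Align the other prefixes with their counterparts. This proves domination.

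It remains to show that no edge meets both $B_i$ and $Y'=Y\cap\Gamma$. Applying (1) to $W\cup Y'\cup B_i$ and $C_{i-1}$ gives
$$f(W\cup B_i\cup Y')\ge f(W\cup Y')=f(W)+f(Y')=f(W\cup B_i)+f(Y').$$
Thus no edge meets both $W\cup B_i$ and $Y'$. ∎

## 6. Computing the cutwidth

**Theorem 6.1.** *Given an integer $k\ge1$ and a hypergraph with edges of size at most $\Delta$, one can find a layout of width at most $k$, or decide that none exists, in time $(\Delta k)^{O(\Delta k)}n^{O(1)}$. For graphs, the running time is $2^{O(k\log k)}n^{O(1)}$.*

We treat components separately. For a connected input, try each vertex $v$ as the last vertex of the layout, and attach a new root $\rho$ by the edge $\{v,\rho\}$. Reject this choice if some vertex now lies in more than $2k$ edges. If the input has a layout of width at most $k$, then the assumptions of Section 4 hold for some choice of $v$.

**Our algorithm.** We maintain a table in the sense of Section 5.3. Initially it orders every atom by vertex number, and we store only the entries that have changed. For each pair $(S,T)$, a fixed rule selects the chain $C_0,\dots,C_m$.

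The first subroutine pushes a limb along a chain. Its input satisfies $C_0\subseteq V(\Lambda)$.

> **Sweep.** Set $a\leftarrow0$. For $i=1,\dots,m$, do the following.
>
> 1. Make both sides of $\Lambda$ normal. If $\Lambda$ improves more than $12k^2$ atoms, record all these improvements in the table and *restart* the main procedure.
> 2. If $C_i\setminus C_a$ is separated, go to the next $i$.
> 3. If some insertion of $B_i$ gives a dominating limb in which $C_i\setminus C_a$ is separated, perform it and go to the next $i$.
> 4. Otherwise call $i$ a *stop*. If $B_i\subseteq V(\Lambda)$, set $a\leftarrow i$ and continue. If not, return $i$.
>
> If the loop finishes, return $m+1$.

Sweep takes polynomial time and replaces $\Lambda$ only by dominating limbs. At the start of iteration $i$, we have $C_{i-1}\subseteq V(\Lambda)$, and $C_{i-1}\setminus C_a$ is separated. By Proposition 5.6, every stop is $a$-critical for the current value of $a$.

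The second subroutine branches over all the choices it lists. Each branch has its own copy of $\Lambda$.

> **Round.** Choose a seed $S\subseteq V(\Lambda)$, and set $T\leftarrow\{\rho\}$. While $\lambda(S,T)\le2k$, take the chain for $(S,T)$ and do either (A) or (B).
>
> **(A)** Add to $T$ a vertex of $C_0\setminus S$ that lies on an edge of $\partial(C_0\setminus S)$.
>
> **(B)** This option requires $C_0\subseteq V(\Lambda)$. Run Sweep, let $i$ be its result, and set $S\leftarrow C_{i-1}$. *Report* $(S,\Lambda)$. Then do one of the following.
>
> - **(B1)** If $i=m+1$, add to $S$ a vertex of $V(\Lambda)\setminus(C_m\cup T)$ that lies on an edge of $\partial C_m$.
> - **(B2)** If $i\le m$, add all of $B_i$ to $T$.
> - **(B3)** If $i\le m$, choose distinct $y\in B_i\cap V(\Lambda)$ and $y'\in B_i$, each on an edge of $\partial B_i$. Add $y$ to $S$ and $y'$ to $T$.

A branch ends if it has no available choice.

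The main procedure stores at most one limb under each *key* $(S,\pi)$, where $S$ is a vertex set and $\pi$ is a pair of short sequences.

> **Main.** Erase all stored limbs, keeping the table. Let $\mathcal L$ always denote the set consisting of the empty limb and the stored limbs. Repeat the following until no new key is filled.
>
> 1. Form every shift of a member of $\mathcal L$. For every ordered pair of members and every pair $\pi$ of short sequences, form one join with profile $\preceq\pi$, if one exists.
> 2. Run Round on each limb formed. For each reported $(S,\Lambda)$ with $S\sqsubseteq V(\Lambda)$, store $\Lambda$ under every empty key $(S,\pi)$ such that the profile of $\Lambda$ is $\preceq\pi$.
>
> If some member of $\mathcal L$ has left side $V\setminus\{\rho\}$, output this side.

Each join in Step 1 is found in polynomial time. For each side, search for a monotone path in a three-dimensional grid, indexed by positions in the two restricted sides and in the target sequence.

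**The number of keys.** A *run* is an execution of Main up to its end or the next restart. The table is fixed during a run.

**Lemma 6.2.** *Each call to Round has at most $(\Delta k)^{O(\Delta k)}n$ branches. During one run, all calls together report at most $(\Delta k)^{O(\Delta k)}n$ different sets $S$.*

*Proof.* Along a branch, $S$ and $T$ only grow. Choices (A) and (B1) increase $\lambda(S,T)$, because $C_0$ and $C_m$ are the least and greatest minimizers. Choice (B3) also increases it, because no minimizer splits an atom.

Consider the number of vertices of $T$ lying on an edge that meets $S$. This number never decreases. It is at most $\Delta\lambda(S,T)$, since every edge meeting both $S$ and $T$ lies in every cut between them. Choice (B2) increases it, because $B_i$ is adjacent to $C_{i-1}$. Hence a branch has $O(\Delta k)$ iterations.

In each iteration, $S$ is a seed or a minimum cut with at most one added vertex. Thus $f(S)\le4k^2$, and there are $(\Delta k)^{O(1)}$ choices. This proves the first assertion.

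For the second assertion, we bound the number of stops on a branch. At most one stop ends each sweep. At any other stop, $C_i\setminus C_a$ lies in $V(\Lambda)$ but is not separated. So this set contains a vertex of the left side adjacent to a vertex of the right side.

The sets $C_i\setminus C_a$ belonging to these stops are pairwise disjoint along the entire branch. Their vertices never change sides afterwards, because later insertions concern only atoms outside $C_i$. Each such stop therefore contributes a different vertex on an edge of $\partial X$, where $X$ is the final left side. There are at most $\Delta k$ such vertices.

Now record the seed, the choices, and the stops of a branch, marking where each sweep ends. This record determines all successive pairs $(S,T)$ and values of $a$, independently of the limb. After the seed, it has $O(\Delta k)$ entries. Given its earlier entries, a stop has $O(k^6)$ possibilities by Lemma 5.5, and every other entry has $(\Delta k)^{O(1)}$ possibilities. Multiplying by the number of seeds proves the lemma. ∎

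**Correctness of the algorithm.** For the next lemma, assume the setting of Section 4.

**Lemma 6.3.** *Suppose that $\Lambda$ dominates $\Lambda(L,z)$ for a nonempty piece $L$. Unless it causes a restart, Round on $\Lambda$ reports a pair $(S,\Lambda')$ such that $\Lambda'$ dominates $\Lambda$ and $L\sqsubseteq S\sqsubseteq V(\Lambda')$.*

*Proof.* We follow a branch with the following invariants:

- $S$ meets every component of $L$;
- $T\cap L=\emptyset$;
- $L\sqsubseteq L\cup S$.

They hold for a seed given by the definition of a piece. They imply $\lambda(S,T)\le f(L\cup S)\le f(L)\le2k$.

Suppose first that $C_0\setminus S$ has a vertex outside $L$. The set $V\setminus L$ is connected and contains $\rho\notin C_0$. Hence some vertex of $(C_0\setminus S)\setminus L$ lies on an edge of $\partial(C_0\setminus S)$. Choose it in (A).

Otherwise $C_0\subseteq L\cup S\subseteq V(\Lambda)$, and we choose (B). Since $S\sqsubseteq C_{i-1}$, Lemma 2.1 shows that replacing $S$ by $C_{i-1}$ preserves the invariants.

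Suppose that $i\le m$. Then $B_i\not\subseteq V(\Lambda)$, so $B_i\not\subseteq L$. If $B_i\cap L=\emptyset$, choose (B2). Otherwise, every component of $L$ has a vertex outside $B_i$, namely in $S$, and so does the connected set $V\setminus L$. There are thus vertices $y\in B_i\cap L$ and $y'\in B_i\setminus L$ on edges of $\partial B_i$. Choose them in (B3).

If $i=m+1$ and $L\not\subseteq C_m$, then some vertex of $L\setminus C_m$ lies on an edge of $\partial C_m$, because $S$ meets every component of $L$. Choose it in (B1).

All these choices preserve the invariants. The branch is finite, so it eventually reports a pair $(S,\Lambda')$ with $L\subseteq S$. Then $L\sqsubseteq S$. Since $S\subseteq V(\Lambda')$ and $L\sqsubseteq V(\Lambda')$, we also have $S\sqsubseteq V(\Lambda')$. ∎

*Proof of Theorem 6.1.* Every output is a layout of the input of width at most $k$, by the definition of a side.

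Suppose that such a layout exists, and consider a correct choice of $v$. By Lemma 6.2, a run fills at most $(\Delta k)^{O(\Delta k)}n$ keys and takes time $(\Delta k)^{O(\Delta k)}n^{O(1)}$.

Every restart improves more than $12k^2$ atoms of one chain. By Lemma 5.2, it lowers the cost of the table entry for some type in $\mathcal A$. Costs are integers between $0$ and $n$, so there are at most $2^{O(k)}n^4$ restarts.

We claim that the set $\mathcal L$ at the end of the last run satisfies the hypothesis of Proposition 4.1. Suppose that a shift or join of its members dominates $\Lambda(L,z)$. By Lemma 2.2, there is a pair $\pi$ of short sequences equivalent under $\preceq$ to the profile of $\Lambda(L,z)$. Step 1 therefore forms a limb dominating $\Lambda(L,z)$.

By Lemma 6.3, some key $(S,\pi)$ with $L\sqsubseteq S$ is filled. The limb $\Lambda''$ stored there has profile $\preceq\pi$ and satisfies $S\sqsubseteq V(\Lambda'')$. It dominates $\Lambda(L,z)$, which proves the claim. Proposition 4.1 now shows that Main outputs a layout.

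Thus, on a positive instance, some choice of $v$ succeeds within the stated time bound. We stop each attempt at this bound, and reject if no attempt succeeds. ∎

## 7. Path-width of graphs of bounded degree

**Corollary 7.1.** *For every fixed $\Delta$, one can decide in time $2^{O(k\log k)}n^{O(1)}$ whether a graph of maximum degree at most $\Delta$ has path-width at most $k$, and if so find a path-decomposition of width at most $k$.*

*Proof.* We may assume that the graph $G$ is connected and has an edge. Form a hypergraph $H$ whose vertices are two copies of each edge of $G$. For every $v\in V(G)$, let $H$ have an edge $e_v$ consisting of all copies of the edges at $v$. These edges have size at most $2\Delta$. We show that the cutwidth of $H$ is the path-width of $G$ plus one.

Given a path-decomposition of $G$, order the vertices of $H$ by the first bag containing the corresponding edge. If a prefix ends at an element assigned to a bag, then that bag contains every $v$ for which the prefix splits $e_v$.

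Conversely, given a layout of $H$, take the bags $\{v:e_v\in\partial X\}$ for its successive prefixes $X$. Each vertex occurs in consecutive bags. Both ends of an edge occur in every bag between its two copies. These bags form a path-decomposition.

Now apply Theorem 6.1 with $k+1$ in place of $k$. ∎

## 8. A lower bound on the running time

We include a short proof that the exponent in Theorem 6.1 must be at least linear. Like Monien and Sudborough [12], we use trees with weighted edges. Choices are forced by the three-branch argument behind the characterizations in [1, 4].

**Theorem 8.1.** *Unless ETH fails, no algorithm decides in time $2^{o(k)}n^{O(1)}$ whether a graph has cutwidth at most $k$.*

*Proof.* We reduce from 1-in-3-SAT with $m$ clauses, each on three distinct variables. By sparsification [7] and the standard linear-size reduction [14], this problem has no $2^{o(m)}$-time algorithm under ETH. List the occurrences of each variable, and call each consecutive pair a *test*. Number the tests from $1$. There are at most $3m$ tests, and each clause takes part in at most six.

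We build a weighted tree in which certain leaves, called *guards*, have *ceilings*. An edge *passes* a vertex in a layout if its ends lie strictly on opposite sides of that vertex. A layout is *valid* if the total weight passing each guard is at most its ceiling.

Start with a path $v_1\cdots v_m$. Give $v_j$ three further neighbors, one for each choice of the unique true literal in clause $j$. These begin the three *branches* at $v_j$. Attach to each such neighbor two *clause guards* with ceiling $4(j-1)+2$. All edges so far have weight $2$.

For each test $t$ involving clause $j$, attach two *test guards* to each of these three neighbors. Their edges have weight $w$ and their ceilings are $4m+3(t-1)+w-1$. For the first occurrence in the test, take $w=2$ if the branch makes the variable true, and $w=1$ otherwise. For the second occurrence, exchange these values.

*A valid layout gives a solution.* Let $s_1,\dots,s_6$ be the guards of clause $1$, in layout order. If $s_1$ and $s_2$ belong to different branches, then two edge-disjoint paths join $\{s_1,s_2\}$ to $\{s_4,s_5,s_6\}$. Both pass $s_3$, exceeding its ceiling. So $s_1,s_2$ share a branch. By symmetry $s_5,s_6$ share a branch, and $s_3,s_4$ belong to the third branch. We select this third branch.

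The path from $s_1$ to $s_6$ uses up the ceilings of $s_3$ and $s_4$. Hence all other vertices outside the two unselected branches lie between $s_3$ and $s_4$. Delete the unselected branches and $s_3,s_4$, and lower all ceilings by $4$. The layout stays valid. Repeat for clauses $2,\dots,m$.

Four guards of test $1$ now remain. If they all have the same weight $w$, then the second is passed by the path from the first to the third, exceeding its ceiling $w-1$. So two have weight $1$ and two have weight $2$, which means that the selected branches agree on the tested variable.

The guards of weight $1$ have ceiling $0$, so they are first and last. Delete them and lower all ceilings by $1$. The other two are then first and last, so delete them and lower all ceilings by $2$. Repeating this for all tests gives a solution.

*A solution gives a valid layout.* Select the branches given by the solution. Place the path and the vertices beginning the selected branches in the middle. On each side, from the outside inward, place the following.

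1. For $j=1,\dots,m$, place one unselected branch at $v_j$, followed by one selected clause guard.
2. For each test in order, place one selected guard of weight $1$, followed by one of weight $2$.

Within an unselected branch, nest the pairs of guards around their common neighbor. Put the clause guards outermost and the test guards in increasing order inward.

Each guard of clause $j$ is passed by weight at most $4(j-1)+2$. Each selected test guard is passed by exactly its ceiling. Each unselected guard of test $t$ is passed by weight at most $4m+2(t-1)$. Thus the layout is valid.

*Removing the ceilings.* Put $k=92m$. This bounds the total weight and exceeds every ceiling. Replace weights by parallel edges. Join each guard $x$, of ceiling $c$, to a new vertex $x'$ by $k-c$ parallel edges.

A layout of width at most $k$ restricts to a valid layout, as one sees from the gap next to $x$ in the direction of $x'$. Conversely, extend a valid layout by placing each $x'$ next to $x$, on the side away from the tree neighbor of $x$. This gives width at most $k$.

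Finally, subdividing every edge preserves cutwidth and makes the graph simple. The graph has size polynomial in $m$, and $k=O(m)$. ∎

## 9. Concluding remarks

Under ETH, the best exponent for computing cutwidth lies between $k$ and $k\log k$, up to constant factors. Our algorithm is polynomial in $n$, whereas those of [6, 16] are linear. It would be interesting to remove the logarithm and to recover linear time.

We have not settled the corresponding problem for path-width in general. For maximum degree $\Delta$, our proof gives time $(\Delta k)^{O(\Delta k)}n^{O(1)}$, whose exponent is subquadratic when $\Delta=o(k/\log k)$. The degree enters when we count seeds, choices, and stops, because one boundary edge of the hypergraph can have many vertices.

- Can path-width at most $k$ be decided in time $2^{o(k^2)}n^{O(1)}$ on all graphs?

## References

1. I. Adler, M. M. Kanté, and O. Kwon. Linear rank-width of distance-hereditary graphs I. A polynomial-time algorithm. *Algorithmica* 78, 2017. First posted on arXiv in 2014.
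2. H. L. Bodlaender, L. Jaffke, and J. A. Telle. Typical sequences revisited — computing width parameters of graphs. arXiv:1905.03643.
3. H. L. Bodlaender and T. Kloks. Efficient and constructive algorithms for the pathwidth and treewidth of graphs. *J. Algorithms* 21:358–402, 1996.
4. J. A. Ellis, I. H. Sudborough, and J. S. Turner. The vertex separation and search number of a graph. *Inf. Comput.* 113:50–79, 1994.
5. M. Fürer. Faster computation of path-width. arXiv:1606.06566.
6. A. C. Giannopoulou, Mi. Pilipczuk, J.-F. Raymond, D. M. Thilikos, and M. Wrochna. Cutwidth: obstructions and algorithmic aspects. *Algorithmica* 81, 2019.
7. R. Impagliazzo, R. Paturi, and F. Zane. Which problems have strongly exponential complexity? *J. Comput. Syst. Sci.* 63:512–530, 2001.
8. K. Jacobsen, K. Jansen, L. Pirotton, and B. Schumacher. New insights into the parameterized complexity of cutwidth. arXiv:2611.34501.
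9. T. Korhonen and D. Lokshtanov. An improved parameterized algorithm for treewidth. arXiv:2211.07154.
10. D. Marx. Parameterized graph separation problems. *Theoret. Comput. Sci.* 351, 2006.
11. D. Marx, B. O'Sullivan, and I. Razgon. Finding small separators in linear time via treewidth reduction. *ACM Trans. Algorithms* 9, 2013.
12. B. Monien and I. H. Sudborough. Min cut is NP-complete for edge weighted trees. *Theoret. Comput. Sci.* 58, 1988.
13. H. Nagamochi. Linear layouts in submodular systems. *ISAAC*, 2012.
14. T. J. Schaefer. The complexity of satisfiability problems. *STOC*, 1978.
15. H. Tamaki. A polynomial time algorithm for bounded directed pathwidth. *WG*, 2011.
16. D. M. Thilikos, M. Serna, and H. L. Bodlaender. Cutwidth I: A linear time fixed parameter algorithm. *J. Algorithms* 56, 2005.
17. M. Yannakakis. A polynomial algorithm for the min-cut linear arrangement of trees. *J. ACM* 32, 1985.
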